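\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\ls}{\lesssim}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Mean Curvature Flows with Any Multiplicity at Infinite Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed embedded self-shrinker in $\R^3$, with any multiplicity, is the blow-down of a closed, connected, smoothly embedded ancient mean curvature flow. In a three-manifold, every multiple of a closed embedded two-sided minimal surface is the backward limit of a connected embedded flow if the surface is unstable, and the forward limit of one if it is strictly stable. No symmetry is assumed.
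\end{abstract}
\maketitle

\section{Introduction}

Ancient and immortal solutions to mean curvature flow (MCF) exist for all negative and all positive times, respectively. Their limits at infinite time are minimal surfaces or, after rescaling, self-shrinkers, possibly counted with multiplicity. At a finite time, Bamler and Kleiner \cite{BK} proved that embedded surfaces cannot develop higher multiplicity. At infinite time a disjoint union of flows can do so for trivial reasons, and the real problem is to find which surfaces and multiplicities arise from \emph{connected} smooth embedded flows.

Chen and Sun \cite{CS1,CS2}, following an example of Evans and Ilmanen \cite[Appendix E]{Ilm}, found rotationally symmetric flows that converge with multiplicity two to a plane in $\R^3$ or to a slice of $S^n\times[-1,1]$. To our knowledge, three questions have remained open for connected embedded flows and two-sided limits. Can an immortal flow converge with multiplicity greater than two? Does higher multiplicity survive a perturbation of the metric? Can the blow-down of an ancient flow be a closed shrinker with multiplicity? We answer all three affirmatively.

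\begin{thm}\label{main}
Let $\Sigma$ be a closed, connected, embedded, two-sided minimal surface in a Riemannian three-manifold $(N,g)$. Let $\lambda$ be the largest eigenvalue of its Jacobi operator, and let $m\ge2$.
\begin{enumerate}
\item If $\Sigma$ is strictly stable $(\lambda<0)$, there is a smooth MCF $M_t$, $t\ge0$, which converges to $m\Sigma$ as $t\to\infty$.
\item If $\Sigma$ is unstable $(\lambda>0)$, there is a smooth MCF $M_t$, $t\le0$, which converges to $m\Sigma$ as $t\to-\infty$.
\end{enumerate}
In both cases $M_t$ is embedded and diffeomorphic to the connected sum of $m$ copies of $\Sigma$. The convergence is in the varifold and Hausdorff senses, and $\max_{M_t}|A|=e^{(|\lambda|+o(1))|t|}$.
\end{thm}

\begin{thm}\label{shrinker}
Let $\Sigma\subset\R^3$ be a closed, connected, embedded self-shrinker and let $m\ge2$. There is a smooth ancient MCF $M_t\subset\R^3$, $t\le-1$, of closed, connected, embedded, non-convex surfaces of genus $m\cdot\operatorname{genus}(\Sigma)$ and bounded entropy, such that $M_t/\sqrt{-t}\to m\Sigma$ as $t\to-\infty$.
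\end{thm}

Informally, each solution is a stack of $m$ copies of $\Sigma$ in which consecutive sheets are joined by one small catenoidal neck. The necks shrink to points at infinite time.

Our starting point is the construction of ancient stacked pancakes by Mramor and Yudowitz \cite{MY}. A catenoidal neck is unstable: it tends either to pinch or to open. They tune its initial size by a continuity argument so that it does neither before a geometrically defined stopping time, and then take a limit of these ``old-but-not-ancient'' flows. Related interpolation arguments appear in \cite{CS1,CS2}. We keep this scheme, with one parameter per neck and a degree argument of the kind used in \cite{MZ}.

The works \cite{MY,CS1,CS2} control the neck by rotational symmetry and the Sturmian principle. Neither is available here, and our necks move freely along $\Sigma$. We control them through the dissipation $\int H^2$, which is scale invariant for surfaces. It obeys a critical differential inequality (Lemma \ref{key}), and an expansion of the area (Lemma \ref{energy}) is just sharp enough to integrate that inequality. The logarithmic description of the sheets is modeled on the doubling constructions of Kapouleas \cite{Kap}, the force between necks on Traizet's balancing condition \cite{Tra}, and the energy comparison on the theory of Ginzburg--Landau vortices \cite{BOS}.

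The theorems have several consequences. First, strictly stable surfaces persist when the metric is perturbed. If $N$ is closed and orientable with $H_2(N;\mathbb Z)\ne0$, then minimizing area in a homology class produces one for every bumpy metric, and bumpy metrics are generic \cite{Wh}. Thus infinite time singularities of every multiplicity occur for generic metrics on such manifolds. This contrasts with min-max theory \cite{Zhou}, and shows that the multiplicities allowed in \cite{MS} all occur. It is consistent with the conjectures in \cite{CS2} that higher multiplicity in forward time requires a stable limit and special initial data. In backward time we get a characterization.

\begin{cor}\label{iff}
In the setting of Theorem \ref{main}, assume $\lambda\ne0$. Then $m\Sigma$ is the backward limit, in the varifold and Hausdorff senses, of a closed connected embedded ancient MCF if and only if $\Sigma$ is unstable.
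\end{cor}

Second, the ancient flows previously constructed from closed minimal surfaces and shrinkers \cite{BLM,CM,CCMS} are multiplicity one perturbations. The known connected examples with higher multiplicity in Euclidean space, such as pancakes \cite{BLT,MY} and wing-like translators \cite{CSS}, have a plane or cylinder as blow-down. When $\Sigma$ is the round sphere, Theorem \ref{shrinker} gives non-convex ancient embedded two-spheres with every multiplicity. So the double sphere with a neck, which is the model scenario excluded in \cite{BK}, does occur in backward time. Nothing similar happens for curves: closed embedded ancient curves of finite entropy in the plane are convex \cite{CSSZ}.

We do not treat the degenerate case $\lambda=0$, and the proof is specific to surfaces.

\section{Preliminaries}

\subsection{Weighted flows}
To prove both theorems at once, fix $f\in C^\infty(N)$ and put $d\mu=e^{-f}d\cH^2$ and $\cA(M)=\mu(M)$. The gradient flow of $\cA$ has normal velocity $V=-H+\partial_\nu f$. This is MCF when $f=0$, and rescaled MCF when $N=\R^3$ and $f=|x|^2/4$. Integrals, norms and inner products are taken with respect to $\mu$ unless stated otherwise, and $\|\cdot\|$ is the $L^2$ norm. Set
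\[
L_M=\Delta-\nabla f\cdot\nabla+|A|^2+(\operatorname{Ric}+\operatorname{Hess}f)(\nu,\nu),\qquad Q(w)=-\ip{L_Mw}{w},\qquad D=\|V\|^2 .
\]
Along the flow $\partial_td\mu=-V^2d\mu$ and $\partial_tV=L_MV$. Hence
\begin{equation}\label{diss}
\cA'=-D,\qquad D'=-2Q(V)-\int V^4 .
\end{equation}
Moving $M$ by the flow of an ambient vector field $Y$ gives
\begin{equation}\label{jac}
L_M\ip{Y}{\nu}=-Y^\top\cdot\nabla V+E_Y .
\end{equation}
Here $E_Y$ is the variation of $V$ when $M$ is held fixed and $(g,f)$ varies by $(k,Yf)$, where $k=\operatorname{Lie}_Yg$. It is a sum of contractions of $k\otimes A$, $k\otimes df$, $\nabla k$ and $d(Yf)$ with $\nu$.

Let $\Sigma$ be closed, connected, embedded and two-sided, with $V=0$. Put $L=L_\Sigma$ and assume that its largest eigenvalue $\lambda$ is nonzero. Let $\phi>0$ be the corresponding eigenfunction with $\|\phi\|=1$, and write $w^\perp=w-\ip w\phi\phi$. In Fermi coordinates $(x,z)$ the graph of a small function $u$ flows by
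\begin{equation}\label{graph}
\partial_tu=Lu+\mathcal R(u),\qquad |\mathcal R(u)|\le C(|u|+|\nabla u|^2)|\nabla^2u|+C(u^2+|\nabla u|^2).
\end{equation}
Functions and vector fields on $\Sigma$ are extended independently of $z$. We write $n=\ip\nu{\partial_z}$.

Let $\cC=\{|y|=\cosh\zeta\}\subset\R^2\times\R$ be the catenoid. We use two facts about it. First, a complete connected minimal surface of finite total curvature with two embedded ends is a catenoid \cite{Sch}. Second, the Gauss map identifies functions of finite Dirichlet energy on $\cC$ with $H^1(S^2)$, and $Q_{\cC}$ with $\int_{S^2}|\nabla w|^2-2w^2$. Consequently $L_\cC$ has exactly one positive $L^2$ eigenvalue, with a positive, exponentially decaying eigenfunction $\psi$. Moreover, if $w$ has finite energy and $\int_\cC w\psi=0$, then $Q_\cC(w)\ge0$, with equality only for linear combinations of the components of $\nu$.

\subsection{Stacks}
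Fix an even smooth function $\vartheta\ge0$ supported in $[-\frac12,\frac12]$ with $\int_\cC\vartheta(n)=1$. The next definition involves constants $K,R\gg1$ and $0<\kappa,h_*\ll1$. Throughout, terms that refer to a neck of index $0$ or $m$ are omitted.

\begin{defn}
A \textbf{stack} is a closed embedded surface $M$ that is the union of necks $\cN_1,\dots,\cN_{m-1}$ and $m$ sheets with the following properties.
\begin{itemize}
\item[(S1)] In the coordinates $(y,\zeta)\mapsto(\exp_{p_j}(\rho_jy),z_j+\rho_j\zeta)$, the neck $\cN_j$ is a normal graph over $\cC\cap\{|y|\le4R\}$ with $C^2$ norm at most $R^{-2}$. The parameters are normalized as follows. With $\vartheta_j=\vartheta(n)1_{\cN_j}$, the measure $\vartheta_j\,d\cH^2$ has mass $\rho_j^2$, and its center of mass in $\Sigma\times\R$ is $(p_j,z_j)$.
\item[(S2)] Let $d_j=\dist_\Sigma(\cdot,p_j)$. The $j$th sheet is the graph of a function $u_j$ over $\{d_{j-1}\ge R\rho_{j-1},\ d_j\ge R\rho_j\}$. It overlaps the upper end of $\cN_{j-1}$ and the lower end of $\cN_j$, and there are no other overlaps.
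\end{itemize}
Extend $u_j$ to a function $v_j$ on $\Sigma$ as follows. On the \textbf{holes} $\{d_i\le2R\rho_i\}$, $i=j-1,j$, set $v_j=\chi u_j+(1-\chi)z_i$, where $\chi$ is a fixed function of $d_i/(R\rho_i)$ which rises from $0$ to $1$ on $[1,2]$. Put
\[
\beta_j=\ip{v_j}\phi,\qquad h_j=\beta_{j+1}-\beta_j,\qquad h=\sum h_j,\qquad d=\min\{1,\min_jd_j(p_{j+1})\}.
\]
Define the small number $\rho$ by $h=\rho\ell$, where $\ell=\log(1/\rho)$. We require:
\begin{itemize}
\item[(S3)] $0<h\le h_*$, \ $|\nabla u_j|+\rho|\nabla^2u_j|\le2/R$, \ $K^{-1}\le\rho_j/\rho\le K$, \ $|v_j|\le Kh$, \ $d\ge\rho^\kappa$, and $D\le\rho^{2-\kappa}$.
\end{itemize}
\end{defn}

The constants are chosen in the order $K,R,\kappa,h_*$. Constants in $\ls$ and $O(\cdot)$ may depend on $K$ and $R$ but not on $\kappa$ or $h_*$. Constants called $C_0,c_0$ depend only on $N,g,f,\Sigma,m$. The symbol $o(1)$ denotes a quantity that tends to zero uniformly as $h_*\to0$.

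Put $r_j=\rho+d_j$. Let $r=r_j$ on $\cN_j$. On the $j$th sheet, and in statements about $v_j$, let $r=\min(r_{j-1},r_j)$. We also write
\begin{gather*}
e_j=e^{-f(p_j)},\qquad g_j=h_j\phi(p_j),\qquad b=\int_Mz\phi,\\
I=\sum_j\|\nabla v_j^\perp\|^2,\qquad I_0=\frac\pi\ell\sum_je_jg_j^2 .
\end{gather*}

In the rest of this section $M_t$, $0\le t\le T$, is a flow of stacks whose initial surface satisfies $|\nabla^kA|\ls_k\rho^{-1-k}$ for all $k$. We put $F_j=Lv_j-\partial_tv_j$.

\begin{lem}\label{structure}
At every time the following hold.
\begin{enumerate}
\item $|p_j'|\ls D^{1/2}/\rho$ and $\|\partial_tv_j\|\ls D^{1/2}$.
\item $\|r^{3/4}\nabla v_j\|+\|r^{3/4}\nabla^2v_j\|\ls\rho^{3/4}$, \ $\|\nabla v_j\|_4\ls\rho^{1/2}$, \ $|\nabla v_j|\ls(\rho/r)^{1/2}$, and $\|r^{5/4}F_j\|\ls\rho^{5/4}$.
\item $h'/h$ and $\rho'/\rho$ equal $\lambda+O(1/\ell)$, and $|\nabla^kA|\ls_k\rho^{-1-k}$ for all $k$.
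\item As $h_*\to0$, the surface in the coordinates of \textup{(S1)} converges locally smoothly to $\cC$ along the $j$th neck and its two sheets. Also $\rho|A|\to0$ where $r/\rho\to\infty$. The inequality in \textup{(S1)} and the bound on the derivatives of $u_j$ in \textup{(S3)} are strict.
\item The integral of $F_j\,d\cH^2$ over $B(p_i,\rho^{1/2})$ is $2\pi\rho_i+o(\rho)$ for $i=j-1$, and $-2\pi\rho_i+o(\rho)$ for $i=j$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $|A|+|V|\ls1/\rho$ and $\partial_tn=-\nabla z\cdot\nabla V+O(|V|)$. Differentiating the normalization in (S1) and integrating by parts gives
\[
|\rho_j'|+|p_j'|+|z_j'|\ls\rho^{-2}\int_{\cN_j}|V|\ls D^{1/2}/\rho .
\]
This proves (1). It also shows that $|Lv_j|+|F_j|\ls1/\rho$ on the holes. Elsewhere $F_j=-\mathcal R(v_j)$.

The function $r^{3/2}$ is a Muckenhoupt $A_2$ weight with uniformly bounded constant. Calder\'on--Zygmund operators are bounded on $L^2$ with such weights \cite{CF}, so
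\[
\|r^{3/4}\nabla v_j\|+\|r^{3/4}\nabla^2v_j\|\le C_0\big(\|r^{3/4}Lv_j\|+\|v_j\|_\infty\big).
\]
Outside the holes $|\nabla v_j|\le2/R$. For $R$ large the derivative terms in $\mathcal R(v_j)$ can therefore be absorbed, which leaves $O(\rho^{3/4}+D^{1/2}+h)=O(\rho^{3/4})$. H\"older's inequality gives $\|\nabla^2v_j\|_{4/3}+\|\nabla v_j\|_{4/3}\ls\rho^{1/2}$, and Sobolev's gives $\|\nabla v_j\|_4\ls\rho^{1/2}$. On a ball $B$ about a point, of radius a small multiple of $r$, Morrey's inequality and $|\nabla^2v_j|\ls1/\rho$ give
\[
|\nabla v_j|\ls r^{-1/2}\|\nabla v_j\|_4+r^{1/7}\|\nabla^2v_j\|_{L^{7/3}(B)}\ls(\rho/r)^{1/2}.
\]
Inserting these bounds in \eqref{graph} gives the estimate for $F_j$, and (2) follows. In particular
\begin{equation}\label{tail}
\|F_j\|\ls1,\qquad \|F_j\|_{L^1(r\ge\Lambda\rho)}\ls\Lambda^{-1/4}\rho\quad(\Lambda\ge1).
\end{equation}

Since $\beta_j'=\lambda\beta_j-\ip{F_j}\phi$, we get $h'=\lambda h+O(\rho)$. So $\rho$ is almost constant over times of order $\rho^2$, and the standard derivative estimates for flows of bounded curvature complete the proof of (3).

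Since $D\to0$, a subsequential limit at the scale of a neck is a complete minimal annulus. By (2) it has finite total curvature and two graphical ends whose slopes tend to zero. It is therefore a vertical catenoid, and the normalization forces it to be $\cC$. Where $r/\rho\to\infty$, interpolation between (2) and (3) gives $\rho|A|\to0$. On $\cC\cap\{|y|\ge R\}$ the quantity $|\nabla u|+\rho|\nabla^2u|$ is at most $(1+C_0K/R)/R<2/R$. This proves (4).

For (5), by \eqref{tail} it suffices to integrate over $B(p_i,\Lambda\rho)$ and then let $\Lambda\to\infty$. There $\partial_tv_j$ and the lower order terms of $Lv_j$ contribute $o(\rho)$. By (4), the flux of $\nabla v_j$ is that of a catenoid end.
\end{proof}

Let $S_\theta=e^{\theta L}$ and $\cG=\int_0^1S_\theta\,d\theta$. With respect to $\cH^2$, the kernel of $\cG$ is $-\frac1{2\pi}\log\dist+O(1)$, and the gradient of the error is $O(\dist^{-1/2})$. Put
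\[
\Gamma_j=\rho_j\log(1/r_j)-\rho_{j-1}\log(1/r_{j-1}).
\]

\begin{lem}\label{green}
We have $\|\cG F_j+\Gamma_j\|_\infty=o(h)$. If $\rho^{3/4}\le\alpha\le\ell^{-4}$, then $\nabla(\cG F_j+\Gamma_j)$ is $o(\rho)$ in $L^2(\{\alpha/10\le r\le10\alpha\})$.
\end{lem}

\begin{proof}
Split $F_j$ according to the nearer point $p_i$, and then into pieces $F^k$ supported where $2^k\rho\le r<2^{k+1}\rho$. Lemma \ref{structure}(2) gives $\|F^k\|_1+2^k\rho\|F^k\|\ls2^{-k/4}\rho$. Hence
\[
\cG F^k=\frac1{2\pi}\Big(\int F^kd\cH^2\Big)\log\frac1{r_i}+O\big((k+1)2^{-k/4}\rho\big).
\]
Summing and using Lemma \ref{structure}(5) proves the first claim. For the second, the pieces with $2^k\rho\le\rho^{7/8}$ act on the given region as point masses, up to $o(\rho)$. Each remaining piece contributes $O(2^{-k/4}\rho)$ by Young's inequality, and these contributions sum to $o(\rho)$.
\end{proof}

Let $\Pi$ be the spectral projection of $L_M$ onto its $m-1$ largest eigenvalues. Put
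\[
D_+=\|\Pi V\|^2,\qquad a=(\ip{\Pi V}{\vartheta_j})_{j=1}^{m-1}.
\]

\begin{lem}\label{spec}
The $m-1$ largest eigenvalues of $L_M$ are comparable to $\rho^{-2}$, and the others are at most $o(\rho^{-2})$. The range of $\Pi$ is $o(1)$-close to the span of rescaled, cut off copies of $\psi$, one on each neck. Every $w$ in this range satisfies $\|e^{cr/\rho}w\|+\rho\|e^{cr/\rho}\nabla w\|\ls\|w\|$. In particular $|a|$ is comparable to $\rho D_+^{1/2}$.
\end{lem}

\begin{proof}
This is the usual localization argument for separated potential wells \cite{Sim}. For a partition with $\sum\chi_i^2=1$ one has
\begin{equation}\label{IMS}
Q(w)=\sum Q(\chi_iw)-\sum\int|\nabla\chi_i|^2w^2 .
\end{equation}
Cut at $r\approx\Lambda\rho$ and let $h_*\to0$, then $\Lambda\to\infty$. By Lemma \ref{structure}(4), each neck contributes the form $Q_\cC$. The outer potential and the cutoff error are $o(\rho^{-2})$. The min-max principle, with the copies of $\psi$ as test functions, gives the first two statements. Testing the eigenvalue equation with $e^{2cr/\rho}w$ gives the decay. The last statement holds because $\psi>0$.
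\end{proof}

\section{Construction of the Ancient and Immortal Solutions}

We look for flows which remain stacks for a very long time. There are two things to check:
\begin{enumerate}
\item A flow can leave the class of stacks only through finitely many unstable quantities, and it does so transversally.
\item For some choice of initial data it does not leave at all.
\end{enumerate}
We first state (1) and deduce (2) from it. The proof of (1) occupies Sections \ref{sheets} and \ref{necks}.

\subsection{The approximating flows and the continuity argument}
Let $\mathcal P$ be the set of $(\xi,\xi_0)\in\R^{m-1}\times\R$ with $|\xi|\le1$ and $|\xi_0|\le1$. When $\lambda>0$ we set $\xi_0=0$ and regard $\mathcal P$ as a ball in $\R^{m-1}$.

\begin{lem}\label{initial}
For every sufficiently small $\eps>0$ there is a continuous family of stacks indexed by $\mathcal P$, for which all inequalities in \textup{(S1)} and \textup{(S3)} are strict and the following hold.
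\begin{enumerate}
\item $h_j=(1+o(1))\eps/(m-1)$, \ $D\le\rho^{2-3\kappa/4}$, and $|\nabla^kA|\ls_k\rho^{-1-k}$.
\item $\|v_j^\perp\|+\|Lv_j^\perp\|_1\ls\rho$, \ $\|Lv_j^\perp\|\ls1$, and $I=I_0+o(\rho^2\ell)$.
\item $b=m\xi_0\eps^{5/4}+O(\eps^2)$. If $|\xi|=1$, then $D_+>\rho^{2-\kappa/2}$ and $a\cdot\xi>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix distinct points $q_1,\dots,q_{m-1}\in\Sigma$. Fix cutoffs $\eta_j$, equal to $1$ near $q_j$, with small disjoint supports on which $\phi>\frac34\phi(q_j)$. Cut off $\phi-\phi(q_j)$ at scale $\sqrt\eps$ to obtain a function $\tilde\phi$ that equals $\phi(q_j)$ on $B(q_j,\sqrt\eps)$ and equals $\phi$ outside the balls $B(q_j,2\sqrt\eps)$. Then $\|\nabla^2\tilde\phi\|\ls1$. Let $\varrho_j$ be the small solution of $2\varrho_j\log(2/\varrho_j)=\eps\phi(q_j)/(m-1)$, and put
\begin{gather*}
\gamma_j=\eta_j\varrho_j\Big(\log\frac2{\varrho_j}-\operatorname{arccosh}\frac{\dist(\cdot,q_j)}{\varrho_j}\Big)\ge0,\qquad
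\beta_j^0=\Big(j-\frac{m+1}2\Big)\frac\eps{m-1}+\xi_0\eps^{5/4},\\
u_j=\beta_j^0\tilde\phi+\gamma_j-\gamma_{j-1}.
\end{gather*}
Over $B(q_j,\sqrt\eps)$ the graphs of $u_j$ and $u_{j+1}$ join to form a coordinate catenoid of waist $\varrho_j$. Outside this ball $2\gamma_j\le(\frac12+o(1))\eps\phi(q_j)/(m-1)$, so $u_{j+1}>u_j$. Thus the graphs form a smooth embedded surface. The coordinate catenoid is minimal for the Euclidean metric and $\Sigma$ is stationary, so
\[
|V|\ls h\rho/r^2+\rho/r+h(1+|\nabla^2\tilde\phi|),\qquad\text{and hence}\qquad D\ls h^2 .
\]
Now take the normal graph of $\delta\sum\xi_j\vartheta_j$ over this surface, with $\delta=\eps^{2-\kappa/3}$. In $L^2$ the new velocity is
\[
\delta\sum\xi_jL_M\vartheta_j+O(h+\delta^2/\rho^2).
\]
So $D\ls\delta^2/\rho^2\le\rho^{2-2\kappa/3-o(1)}$. Also $\rho_j/\rho=\phi(q_j)/(2m-2)+o(1)$ and $|v_j|\le C_0h$, so we have a stack if $K$ is large.

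The function $v_j-\beta_j^0\phi$ is a smoothed copy of $\gamma_j-\gamma_{j-1}$ plus the negligible term $\beta_j^0(\tilde\phi-\phi)$. It satisfies the bounds claimed for $v_j^\perp$, and its Dirichlet energy is $2\pi\ell(e_j\varrho_j^2+e_{j-1}\varrho_{j-1}^2)+O(\rho^2)$. Since $2\varrho_j\ell=(1+o(1))g_j$, items (1) and (2) follow. The $\gamma_j$ cancel in $\sum u_j$, which gives the formula for $b$. Finally, Lemma \ref{spec} gives $a_j=\delta(c_j\xi_j+o(1))$ with $c_j$ comparable to $1$. This proves (3).
\end{proof}

\begin{defn}
A flow starting from one of these surfaces is \textbf{trapped} on $[0,T]$ if at every time in $[0,T]$ it is a stack with
\[
D_+\le\rho^{2-\kappa/2}\qquad\text{and}\qquad|b|\le h^{5/4}.
\]
\end{defn}

\begin{prop}\label{trap}
The constants can be chosen so that the following hold along every trapped flow.
\begin{enumerate}
\item All inequalities in \textup{(S1)} and \textup{(S3)} are strict, except possibly $h\le h_*$. Also $h_j\ge c_0h$ and $\|v_j^\perp\|\ls\rho$.
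\item If $D_+=\rho^{2-\kappa/2}$, then $D_+/\rho^{2-\kappa/2}$ has positive time derivative.
\item If $|b|=h^{5/4}$, then $\log(|b|/h^{5/4})$ has time derivative $-\lambda/4+o(1)$.
\end{enumerate}
\end{prop}

\begin{prop}\label{shoot}
For each small $\eps$ there is a parameter in $\mathcal P$ whose flow is trapped for all $t\ge0$ if $\lambda<0$, and trapped until $h=h_*$ if $\lambda>0$.
\end{prop}

\begin{proof}
If $\lambda<0$, put $\Xi=\max\{D_+/\rho^{2-\kappa/2},|b|/h^{5/4}\}$. If $\lambda>0$, put $\Xi=D_+/\rho^{2-\kappa/2}$. In the latter case $|b|<h^{5/4}$ initially, and Proposition \ref{trap}(3) preserves this inequality.

A trapped flow has bounded curvature on bounded time intervals, so it extends smoothly. By Proposition \ref{trap}(1), it can cease to be trapped only when $\Xi$ reaches $1$ or $h$ reaches $h_*$. The second possibility does not arise if $\lambda<0$, since then $h$ decreases.

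Suppose the proposition fails. Then every parameter has a finite first time $T\ge0$ with $\Xi\ge1$, and $h(T)<h_*$. If $\Xi(T)=1$, then $\Xi>1$ immediately afterwards, by Proposition \ref{trap}(2) and (3). Continuous dependence of the flow on its initial data therefore makes $T$ continuous on $\mathcal P$.

Consider the map $(\xi,\xi_0)\mapsto(a(T),b(T))$, with the last components omitted if $\lambda>0$. It is continuous, and nowhere zero by Lemma \ref{spec}. On $\partial\mathcal P$, Lemma \ref{initial}(3) gives $T=0$ and either $a\cdot\xi>0$ or $b\xi_0>0$. So the linear homotopy from its boundary values to the inclusion has no zero. The boundary map then has degree one, which is impossible for a nonvanishing map on $\mathcal P$.
\end{proof}

\subsection{Control of the sheets and of the neck positions}\label{sheets}
From now on we consider a trapped flow.

\begin{lem}\label{duhamel}
\begin{enumerate}
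\item $\|v_j^\perp\|\ls\rho$, \ $\|\nabla v_j\|\ls h$, and $\|r\nabla^2v_j\|\ls h+D^{1/2}$.
\item For every $\sigma\in[\rho^2,\frac12]$, the function $\omega_j=v_j^\perp+\cG F_j$ satisfies
\[
\|\omega_j\|_\infty+\|\nabla\omega_j\|\ls\mathcal E_\sigma:=\rho\log(1/\sigma)+\sqrt\sigma\,(D^{1/2}+h).
\]
\item If $\rho^{3/4}\le\alpha\le\ell^{-4}$ and $\alpha D^{1/2}\le\rho/\ell$, then $\nabla(v_j-\Gamma_j)$ is $o(\rho)$ in $L^2(\{\alpha/10\le r\le10\alpha\})$.
\end{enumerate}
\end{lem}

\begin{proof}
Call $\Phi$ a \emph{source} if $\|\Phi\|_1\ls\rho$ and $\|\Phi\|\ls1$. For $\theta\le3$, heat kernel bounds give
\begin{gather*}
\|S_\theta\Phi\|\ls\rho\theta^{-1/2},\qquad\|\nabla S_\theta\Phi\|_\infty\ls\rho\theta^{-3/2},\\
\|S_\theta\Phi\|_\infty+\|\nabla S_\theta\Phi\|\ls\min(\rho/\theta,\theta^{-1/2}).
\end{gather*}
By \eqref{tail} and Lemma \ref{initial}(2), $F_j$ and $Lv_j^\perp(0)$ are sources. We have
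\[
v_j^\perp(t)=S_tv_j^\perp(0)-\int_0^tS_\theta F_j^\perp(t-\theta)\,d\theta,\qquad
v_j^\perp(0)=S_1v_j^\perp(0)-\cG Lv_j^\perp(0).
\]
Let $2\gamma$ be the gap between the two largest eigenvalues of $L$. On $\phi^\perp$ the norm of $S_\theta$ is $e^{(\lambda-2\gamma)\theta}$. On the other hand $\rho(t-\theta)\le e^{(\gamma-\lambda)\theta}\rho(t)$, by Lemma \ref{structure}(3). So the contribution of times $\theta\ge1$ is $O(\rho)$ in $C^1$. Hence $v_j^\perp(t)$ is the sum of a function that is $O(\rho)$ in $C^1$ and an integral $\int_0^2S_\theta\Phi_\theta\,d\theta$ of sources. This gives the first two bounds in (1). Integration by parts then gives
\[
\|r\nabla^2v_j\|\ls\|rLv_j\|+\|v_j\|_{H^1}\ls\|rF_j\|+D^{1/2}+h\ls h+D^{1/2}.
\]

Since $Lv_j^\perp=F_j+\partial_tv_j-\lambda\beta_j\phi$, we can write $\omega_j=\omega'+\omega''$, where
\[
\omega'=S_\sigma v_j^\perp+\int_\sigma^1S_\theta F_j\,d\theta,\qquad
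\omega''=-\int_0^\sigma S_\theta(\partial_tv_j-\lambda\beta_j\phi)\,d\theta .
\]
The estimates above and Lemma \ref{structure}(1) give
\begin{gather*}
\|\omega'\|_\infty+\|\nabla\omega'\|\ls\rho\log(1/\sigma),\qquad\|\nabla\omega'\|_\infty\ls\rho\sigma^{-1/2},\\
\|\omega''\|_\infty+\|\nabla\omega''\|\ls\sqrt\sigma\,(D^{1/2}+h).
\end{gather*}
This proves (2). For (3), take $\sigma=\ell\alpha^2$ and use Lemma \ref{green}.
\end{proof}

Thus $v_j=\beta_j\phi+\Gamma_j+O(\mathcal E_\sigma)+o(h)$. Since $v_j(p_j)=z_j=v_{j+1}(p_j)$, we obtain the matching relation
\begin{equation}\label{match}
g_j=2\rho_j\ell+O\big(\rho\log(1/d)+\mathcal E_\sigma\big)+o(h).
\end{equation}

\begin{lem}\label{gaps}
We have $b'=\lambda b+O(h^{3/2})$. If $\kappa$ is small, then
\[
h_j\ge c_0h,\qquad C_0^{-1}\le\rho_j/\rho\le C_0,\qquad|v_j|\le C_0h .
\]
\end{lem}

\begin{proof}
Differentiation gives $b'=\int Vn\phi+O(hD^{1/2})$. The integral is minus the first variation of $\cA$ along $\phi\,\partial_z$. Replacing $M$ by the graphs of the $v_j$ changes this variation by $O(\rho^2)$. Since $\|v_j\|_{H^1}\ls h$, the integral equals $\sum\ip{Lv_j}\phi+O(h^2)=\lambda\sum\beta_j+O(h^2)$. Likewise $b=\sum\beta_j+O(h^2)$. This proves the first claim and shows that $\sum\beta_j=o(h)$.

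With $\sigma=\rho^\kappa$ we have $\mathcal E_\sigma\ls\kappa h$, so \eqref{match} becomes
\begin{equation}\label{match2}
2\rho_j\ell=h_j\phi(p_j)+O(\kappa h).
\end{equation}
Since $\rho_j\ge\rho/K$, all $h_j$ are positive when $\kappa$ is small. Put $k_j=\pi e_j\phi(p_j)^2\in[C_0^{-1},C_0]$ and $x_j=e^{-\lambda t}h_j$. We combine $\beta_j'=\lambda\beta_j-\ip{F_j}\phi$ with Lemma \ref{structure}(5), \eqref{tail} and \eqref{match2}. In the slow time $\theta=\int dt/\ell$ this gives
\[
\frac{dx_j}{d\theta}=k_{j+1}x_{j+1}-2k_jx_j+k_{j-1}x_{j-1}+O\Big(\kappa\sum_ix_i\Big).
\]
Without the error term this is an irreducible cooperative system. Over intervals of length at most $1$, its fundamental matrices have nonnegative entries, column sums at most $1$, and diagonal entries at least some $c_0>0$. Over intervals of length exactly $1$, all entries are at least $c_0$. For $\theta\ge1$, variation of constants gives
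\[
x_j(\theta)\ge(c_0-C\kappa)\sum x_i(\theta-1),\qquad\sum x_i(\theta)\le(1+C\kappa)\sum x_i(\theta-1).
\]
For $\theta\le1$ we argue in the same way from the initial values in Lemma \ref{initial}(1). Hence $h_j\ge c_0h$, after decreasing $c_0$.

The bounds on $\rho_j/\rho$ now follow from \eqref{match2}. The $\beta_j$ increase with $j$ and have sum $o(h)$, so $|\beta_j|\le2h$. Finally $v_j=\beta_j\phi+\Gamma_j+O(\kappa h)$ gives $|v_j|\le C_0h$.
\end{proof}

We fix $K$ larger than this $C_0$. The next lemma says that adjacent necks cannot be close at a time of small dissipation, since the force between them would be unbalanced.

\begin{lem}\label{force}
At any time when $D\ls\rho^2\ell^6$, we have $d\ge\ell^{-5}$.
\end{lem}

\begin{proof}
Suppose that $d<\ell^{-5}$ along a sequence with $h_*\to0$. Pass to a subsequence and take the least $j$ for which $d_j(p_{j+1})/d$ stays bounded. Put $\alpha=d_j(p_{j+1})$. Then $d_j(p_{j-1})/\alpha\to\infty$.

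In normal coordinates $y$ at $p_j$, let $X$ be the unit vector pointing to $p_{j+1}$. Let $Y=\chi X$, where $\chi$ is a standard cutoff equal to $1$ for $|y|\le\alpha/4$ and to $0$ for $|y|\ge\alpha/2$. Deform $\cN_j$ and the sheets $j,j+1$ by $Y$. The first variation of $\cA$ is
\begin{equation}\label{small}
-\int V\ip Y\nu=O(D^{1/2}h)=O(\rho^2\ell^4)=o(\rho^2/\alpha).
\end{equation}

We compute it a second way. Since $\nabla Y=O(1)$ for $|y|\le\alpha/4$, we may replace $M$ by the graphs of $v_j,v_{j+1}$ at the cost of $O(\rho^2)$. Since $\Sigma$ is stationary, the weighted area element of a graph is
\begin{equation}\label{element}
\big(1+\tfrac12|\nabla v|^2+O(v^2+|v||\nabla v|^2+|\nabla v|^4)\big)\,d\mu_\Sigma .
\end{equation}
The constant term does not contribute to the variation, and the inner disc contributes $O(h^2)$. On the annulus $\Omega=\{\alpha/4\le|y|\le\alpha/2\}$ we have $|\nabla v_i|^2\ls\rho/\alpha$. So, up to $o(\rho^2/\alpha)$, the variation is the Euclidean integral
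\[
e_j\sum_{i=j,j+1}\int_\Omega\Big(\tfrac12|\nabla v_i|^2\dv Y-\nabla Y(\nabla v_i,\nabla v_i)\Big)dy .
\]
By Lemma \ref{duhamel}(3), we may replace $v_j$ here by $-\rho_j\log|y|$, and $v_{j+1}$ by $\rho_j\log|y|-\rho_{j+1}\log|y-\alpha X|$. If $v=c\log|y|+w$ with $w$ harmonic in the disc, the divergence theorem shows that the integral equals $2\pi c\,\partial_Xw(0)$. Hence the variation is $(2\pi e_j\rho_j\rho_{j+1}+o(\rho^2))/\alpha$. This contradicts \eqref{small}.
\end{proof}

\begin{lem}\label{energy}
Let $\tau=\ell^{-4}$. At every time $t$,
\[
\int_{\max(0,t-\tau)}^tD=o(\rho^2\ell),\qquad d\ge\rho^{o(1)},\qquad I\ls\rho^2\ell .
\]
\end{lem}

\begin{proof}
By the second variation formula, \eqref{element}, and Lemmas \ref{structure}(2) and \ref{duhamel}(1),
\begin{equation}\label{area}
\cA(M_t)-m\cA(\Sigma)=-\frac\lambda2\sum\beta_j^2+\frac12I+O(\rho^2).
\end{equation}
In particular this quantity is $O(h^2)$, so $\int D\ls h^2$ over time intervals of length at most $1$. If $t\ge2\tau$, choose $t_1\in[t-2\tau,t-\tau]$ with $D(t_1)\ls h^2/\tau=\rho^2\ell^6$. Otherwise put $t_1=0$.

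On $[t_1,t]$ each $p_j$ moves by $O(\sqrt\tau h/\rho)=O(1/\ell)$, and each $\beta_j$ changes by $O(\tau h)$. So $I_0$ changes by $o(\rho^2\ell)$, and \eqref{area} gives
\begin{equation}\label{drop}
2\int_{t_1}^tD=I(t_1)-I(t)+O(\rho^2).
\end{equation}

\smallskip\noindent\textbf{Claim 1: At time $t_1$, $I=I_0+o(\rho^2\ell)$.}

For $t_1=0$ this is Lemma \ref{initial}(2). Otherwise $d\ge\ell^{-5}$ by Lemma \ref{force}, and $\sigma=\ell^{-6}$ gives $\mathcal E_\sigma\ls\rho\log\ell$. Thus $\|\nabla\omega_j\|=o(\rho\sqrt\ell)$, and $g_j=2\rho_j\ell+o(h)$ by \eqref{match}. We have $-L\cG F_j=F_j-S_1F_j$ and $\|\cG F_j\|\ls\rho$. Hence Lemma \ref{green}, Lemma \ref{structure}(5) and \eqref{tail} give
\[
\|\nabla\cG F_j\|^2=\ip{F_j}{\cG F_j}+O(\rho^2)=2\pi\ell(e_j\rho_j^2+e_{j-1}\rho_{j-1}^2)+o(\rho^2\ell).
\]
Summing over $j$ proves the claim.

\smallskip\noindent\textbf{Claim 2: At time $t$, $I\ge I_0+c\rho^2\log(1/d)-o(\rho^2\ell)$.}

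Let $G_j$ be $-\log\max(d_j,\rho)$, cut off at a fixed small distance from $p_j$. Green's formula gives
\[
\ip{\nabla w}{\nabla G_j}=(2\pi e_j+O(\rho))\,\overline w+O\Big(\int|w|/r_j\Big),
\]
where $\overline w$ is a weighted mean of $w$ over the circle $\{d_j=\rho\}$. On this circle $v_j=v_{j+1}=z_j$, so $v_j^\perp-v_{j+1}^\perp=g_j+O(\rho h)$. Also $\int|v_i^\perp|/r_j\ls\rho\sqrt\ell$.

Put $\bar\rho_j=g_j/(2\ell)$, which is comparable to $\rho$, and let $w_j=\bar\rho_jG_j-\bar\rho_{j-1}G_{j-1}$. Then
\begin{align*}
\sum\ip{\nabla v_j^\perp}{\nabla w_j}&=I_0+o(\rho^2\ell),\\
\sum\|\nabla w_j\|^2&=I_0-4\pi\sum e_j\bar\rho_j\bar\rho_{j+1}\log\frac1{d_j(p_{j+1})}+O(\rho^2).
\end{align*}
The claim follows from $\|\nabla v_j^\perp\|^2\ge2\ip{\nabla v_j^\perp}{\nabla w_j}-\|\nabla w_j\|^2$.

\smallskip
The two claims and \eqref{drop} give $2\int_{t_1}^tD+c\rho^2\log(1/d)=o(\rho^2\ell)$. Also $I(t)\le I(t_1)+O(\rho^2)\ls\rho^2\ell$.
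\end{proof}

\subsection{Regularity of the necks}\label{necks}
It remains to turn the integral bound on $D$ into a bound at every time. Put $s=\rho^{\kappa/20}$.

\begin{lem}\label{key}
$D'\le C\rho^{-2}(D_++D^2)+s^{-5}D$.
\end{lem}

\begin{proof}
Let $U_j$ be the union of $\cN_j$ with the parts of sheets $j,j+1$ over $\{d_j\le4s\}$. These sets are disjoint by Lemma \ref{energy}. Let $U$ be their union. Choose cutoffs with $\chi_0^2+\chi_1^2=1$, where on each $U_j$ the function $\chi_1$ is a fixed function of $d_j/s$, equal to $1$ for $d_j\le s$ and to $0$ for $d_j\ge2s$. Outside $U$ set $\chi_1=0$.

We first remove the horizontal motion of the necks from $V$. Regard vectors $X_j\in T_{p_j}\Sigma$ as constant fields in normal coordinates. Put $Y=\chi_1X_j$ on $U_j$ and $Y=0$ elsewhere, and let
\[
Z=\ip Y\nu,\qquad W=V-Z .
\]
There are unique $X_j$ and $c_j\in\R$ such that $W-c_jn$ is orthogonal in $L^2(\vartheta_jd\mu)$ to $n$ and to $\ip X\nu$ for all $X\in T_{p_j}\Sigma$. Write $|X|=\max|X_j|$ and $|c|=\max|c_j|$. On the sheets $|Z|\ls|X||\nabla u_i|$. By Lemmas \ref{structure}(2) and \ref{energy},
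\begin{equation}\label{Z}
|X|^2\ls D/\rho^2,\qquad\|Z\|^2\ls|X|^2\rho^2\ell\ls\ell D,\qquad\int Z^4\ls D^2/\rho^2 .
\end{equation}
In particular $\|W\|^2\ls\ell D$.

On $U_j$, the tensor $k=\operatorname{Lie}_Yg$ satisfies $|k|\ls|X|s^{-2}(r+h)$. The other coefficients of $E_Y$ in \eqref{jac}, and the $z$-derivatives of all the coefficients, are $O(|X|s^{-2})$. Moreover $E_Y$ vanishes on $\Sigma$, because $Y$ is tangent to $\Sigma$. Hence
\[
|E_Y|\ls|X|s^{-2}\big((r+h)|\nabla^2u_i|+|\nabla u_i|+h\big)
\]
on the sheets, and $|E_Y|\ls|X|s^{-2}h/\rho$ on the necks. Lemma \ref{duhamel}(1) gives
\begin{equation}\label{E}
\|E_Y\|\ls|X|s^{-2}(h+D^{1/2}).
\end{equation}
We also note that the weighted divergence of $Y^\top$ is
\begin{equation}\label{div}
\dv_\mu Y^\top=VZ+O(|X|/s).
\end{equation}

\smallskip\noindent\textbf{Claim 1: $Q(W)\ge c\,\ell^{-1}\|\nabla W\|^2-C\rho^{-2}\|\Pi W\|^2-Cs^{-2}\ell D$.}

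For $w\in H^1(U)$, let $Q_U(w)$ be the quadratic form integrated over $U$, and let
\[
\|w\|_*^2=\int_U|\nabla w|^2+\rho^{-2}\sum_j\int_{\cN_j}w^2 .
\]
Consider a dyadic ring $\{r\approx2^k\rho\}$ in $U$. Chaining Poincar\'e inequalities from the neck to this ring and applying Sobolev's inequality gives
\begin{equation}\label{ring}
\big(\text{mean of }w^8\text{ on the ring}\big)^{1/4}\ls(k+1)\|w\|_*^2 .
\end{equation}
On the same ring $\int|\nabla^2u_i|^{8/3}\ls\rho^{-2/3}2^{-3k/2}$, by Lemma \ref{structure}(2). Summing with H\"older's inequality, we find
\begin{equation}\label{hardy}
\int_{U\cap\{r\ge\Lambda\rho\}}(1+|A|^2)w^2\ls(\Lambda^{-1/2}+s^2\ell)\|w\|_*^2\qquad(\Lambda\ge1).
\end{equation}

If $w$ satisfies the three orthogonality conditions above on each neck, then
\begin{equation}\label{coer}
Q_U(w)\ge c\|w\|_*^2-C\rho^{-2}\|\Pi(1_Uw)\|^2 .
\end{equation}
Otherwise there is a sequence with $h_*\to0$, $\|w\|_*=1$, $\limsup Q_U(w)\le0$ and $\rho^{-1}\|\Pi(1_Uw)\|\to0$. Take weak limits at the scale of each neck. By \eqref{hardy} the potential terms converge, so the values of $Q_\cC$ on the limits have nonpositive sum. By Lemma \ref{spec} and \eqref{ring}, each limit is orthogonal to $\psi$. Each is therefore a combination of the components of $\nu$, and vanishes by the orthogonality conditions. It follows that $\|w\|_*\to0$, a contradiction.

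Let $J=c_jn$ on $U_j$. We apply \eqref{coer} to $\hat w=\chi_1W-J$. We have $\|J\|_*\ls|c|$, and $|\hat w|\ge|c_j|/2$ on the outermost rings of $U_j$. So \eqref{ring} gives
\begin{equation}\label{loss}
|c|^2+\|\chi_1W\|_*^2\ls\ell\|\hat w\|_*^2 .
\end{equation}
Next we show that $J$ is almost a Jacobi field. By \eqref{jac}, $L_Mn=-\nabla z\cdot\nabla V+O(1+|A|)$. Integrating the first term by parts and using \eqref{hardy}, we get
\[
|Q(J,w)|\ls|c|(D^{1/2}+s)\|w\|_*\ls s|c|\|w\|_*\qquad\text{for }w\in H_0^1(U).
\]
This has three consequences.
\begin{itemize}
\item With $w=\chi_1W$, it gives $|Q(J,\chi_1W)|\ls s|c|\|\chi_1W\|_*$.
\item With $w=\chi_1J$, it gives $|Q_U(J)|\ls s|c|^2$. Indeed, the remaining part $Q_U(J,(1-\chi_1)J)$ is supported where $s\le d_j\le4s$, and there $1+|A|$ has $L^2$ norm $O(s)$.
\item With $w$ equal to $\chi_1$ times an eigenfunction from Lemma \ref{spec}, it gives $\|\Pi(\chi_1J)\|\ls\rho s|c|$.
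\end{itemize}
By the decay in Lemma \ref{spec}, $\Pi$ has norm at most $\rho^2$ on functions supported in $\{r\ge s\}$. Using \eqref{loss}, we conclude that
\[
Q(\chi_1W)=Q_U(\hat w)+O(s\ell)\|\hat w\|_*^2,\qquad
\|\Pi(1_U\hat w)\|\ls\|\Pi W\|+\rho s\sqrt\ell\,\|\hat w\|_*+\rho^2\|W\| .
\]
Since $s\ell\to0$, \eqref{coer} and \eqref{loss} now give
\[
Q(\chi_1W)\ge c\,\ell^{-1}\|\nabla(\chi_1W)\|^2-C\rho^{-2}\|\Pi W\|^2-C\|W\|^2 .
\]
On $\{r\ge s\}$ we have $\int|\nabla^2u_i|^{8/3}=o(1)$. Sobolev's inequality on each sheet then gives $Q(\chi_0W)\ge\frac12\|\nabla(\chi_0W)\|^2-C\|W\|^2$. The claim follows from \eqref{IMS}.

\smallskip\noindent\textbf{Claim 2: $\rho^{-2}\|\Pi W\|^2\ls\rho^{-2}(D_++D^2)+D$.}

We have $\|\Pi Z\|\ls\rho^2\|\Pi L_MZ\|$. Pair \eqref{jac} with a unit eigenfunction and integrate by parts using \eqref{div}. This gives $\|\Pi L_MZ\|\ls|X|D^{1/2}/\rho+\|E_Y\|$. Now use \eqref{Z} and \eqref{E}.

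\smallskip\noindent\textbf{Claim 3: $|X|^2\rho^2\ell\ls D+\rho\|\nabla W\|^2$.}

For $\rho^{3/4}\le\alpha\le\rho^{1/2}$, let $\Omega$ be the ring $\{\alpha\le d_j\le2\alpha\}$ in sheet $j+1$. By Lemma \ref{duhamel}(3),
\[
Z=\pm\rho_j\,X_j\cdot\nabla\log d_j+o(|X_j|\rho)\qquad\text{in }L^2(\Omega).
\]
So the distance in $L^2(\Omega)$ from $Z$ to the constants is at least $c|X_j|\rho$. By Poincar\'e's inequality, the distance from $W$ to the constants is at most $C\alpha\|\nabla W\|_{L^2(\Omega)}$. Hence
\[
|X_j|^2\rho^2\ls\int_\Omega\big(V^2+\rho|\nabla W|^2\big).
\]
The number of disjoint such rings is comparable to $\ell$, and summing over them proves the claim.

\smallskip
We can now finish. By \eqref{jac} and integration by parts,
\begin{align*}
Q(V)-Q(W)&=-\ip{L_MZ}{V+W}\\
&=-\int\big(V^2-\tfrac12Z^2\big)\dv_\mu Y^\top-\int Z\,Y^\top\cdot\nabla W-\ip{E_Y}{V+W}.
\end{align*}
By \eqref{div}, \eqref{Z} and Young's inequality, the first term has absolute value at most
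\[
\tfrac12\int V^4+C\int Z^4+C|X|s^{-1}\ell D\le\tfrac12\int V^4+CD^2/\rho^2+s^{-3}D .
\]
By \eqref{E}, the third term is bounded by
\[
Cs^{-2}\sqrt\ell\,(\ell+D^{1/2}/\rho)D\le CD^2/\rho^2+Cs^{-4}\ell^2D .
\]
For the second term, put $P=|X|^2\rho^2\ell$. For any $\eta>0$ it is bounded by
\[
C|X|^2\rho\sqrt\ell\,\|\nabla W\|\le\eta\,\ell^{-1}\|\nabla W\|^2+C_\eta P^2/\rho^2 .
\]
By Claim 3, either $P\ls D$ or $P\ls\rho\|\nabla W\|^2$. In the first case $P^2/\rho^2\ls D^2/\rho^2$. In the second case we also use $P\ls\ell D$ from \eqref{Z}, and obtain
\[
P^2/\rho^2\ls\ell\rho^{1-\kappa}\|\nabla W\|^2=o(\ell^{-1})\|\nabla W\|^2 .
\]
For small $\eta$, Claim 1 absorbs all the terms containing $\nabla W$. With Claim 2 we arrive at
\[
-2Q(V)\le\int V^4+C\rho^{-2}(D_++D^2)+s^{-5}D .
\]
The lemma follows from \eqref{diss}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{trap}]
Let $\Theta=\max_M(|V|/\rho+|\nabla V|+\rho|\nabla^2V|)$. In the normal parametrization, the time derivatives of the coefficients of $L_M$ of order $2$, $1$ and $0$ are $O(\Theta)$, $O(\Theta/\rho)$ and $O(\Theta/\rho^2)$. By Lemma \ref{spec}, $\Pi$ is the integral of the resolvent over a contour of length $O(\rho^{-2})$ at distance at least $c\rho^{-2}$ from the spectrum. Elliptic estimates at scale $\rho$ then give $\|\Pi'\|\ls\Theta$. Since also $V^2\ls\Theta$, we obtain
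\begin{equation}\label{plus}
D_+'\ge c\rho^{-2}D_+-C\Theta D^{1/2}D_+^{1/2}\ge\tfrac c2\rho^{-2}D_+-C\rho^2\Theta^2D .
\end{equation}
Interpolation with Lemma \ref{structure}(3) gives $\rho^2\Theta\ls D^{1/4}$. So the last term in \eqref{plus} is $O(\rho^{-2}D^{3/2})$, which is negligible when $D_+=\rho^{2-\kappa/2}$. This proves (2). Item (3) follows from Lemmas \ref{gaps} and \ref{structure}(3).

Lemmas \ref{structure}, \ref{duhamel}, \ref{gaps} and \ref{energy} give all of (1) except the strict bound on $D$. For a large constant $C_1$, Lemma \ref{key} and \eqref{plus} give
\begin{equation}\label{gron}
(D-C_1D_+)'\le C\big(\rho^{-2}D+\rho^2\Theta^2+s^{-5}\big)D .
\end{equation}
Fix $t$. There is a time $t_2\ge0$ with $0\le t-t_2\le s^5$ and $D(t_2)\ls\rho^{2-3\kappa/4}$. If $t\le s^5$, take $t_2=0$; otherwise use Lemma \ref{energy} and $s^5=\rho^{\kappa/4}$.

Interior estimates for $\partial_tV=L_MV$ give $\Theta(t')^2\ls\rho^{-6}\int_{t'-\rho^2}^{t'}D$ for $t'\ge\rho^2$. For $t'\le\rho^2$ we use $\Theta\ls\rho^{-2}$. By Lemma \ref{energy}, the integral over $[t_2,t]$ of the coefficient in \eqref{gron} is therefore at most
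\[
C+C\rho^{-2}\int_{\max(0,t-\tau)}^tD=o(\ell).
\]
Since $D_+\le\rho^{2-\kappa/2}$ throughout, Gronwall's inequality yields
\[
D(t)\ls\rho^{2-3\kappa/4}e^{o(\ell)}=\rho^{2-3\kappa/4-o(1)}.
\]
Thus $D(t)<\rho^{2-\kappa}$ when $h_*$ is small.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{shrinker}]
We first work with a general weight $f$. If $\lambda<0$, Proposition \ref{shoot} provides an immortal flow of stacks.

If $\lambda>0$, take the flows of Proposition \ref{shoot} for a sequence $\eps\to0$, and shift time so that $h=h_*$ at $t=0$. By Lemma \ref{structure}(3),
\[
h_*e^{2\lambda t}\le h(t)\le h_*e^{\lambda t/2}
\]
wherever these flows are defined, and their initial times tend to $-\infty$. On compact time intervals their areas and all derivatives of their curvatures are uniformly bounded. A subsequence therefore converges smoothly to an ancient flow of immersions of the same closed connected surface. The description (S1)--(S3) and the estimates above pass to the limit.

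The limit is embedded. As a limit of embedded flows, it can meet itself only in one-sided contacts. By the strong maximum principle, each time slice is then a covering of an embedded surface. We have $\|v_{j+1}-v_j-h_j\phi\|\ls\rho$ and $h_j\ge c_0\rho\ell$. So there is a point $x$ outside all holes at which the $m$ values $u_j(x)$ are distinct. The covering therefore has degree one.

In both cases $\rho=e^{(\lambda+o(1))t}\to0$ at infinite time. The surfaces lie in $\{|z|\ls h\}$, the necks have area $O(\rho^2)$, and $\|\nabla v_j\|\ls h$. Hence $M_t\to m\Sigma$ as varifolds, and $M_t\to\Sigma$ in Hausdorff distance. A stack is a connected sum of $m$ copies of $\Sigma$, and its maximal curvature is comparable to $1/\rho$. With $f=0$ this proves Theorem \ref{main}.

For Theorem \ref{shrinker}, take $f=|x|^2/4$. The potential of $L$ is $|A|^2+\frac12$, so $\lambda>0$. If $\widetilde M_\theta$, $\theta\le0$, is the ancient flow just constructed, then
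\[
M_t=\sqrt{-t}\,\widetilde M_{-\log(-t)},\qquad t\le-1,
\]
is a mean curvature flow with the required blow-down. It is non-convex because it has catenoidal necks. By Huisken's monotonicity formula, its entropy is at most $m$ times that of $\Sigma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{iff}]
Existence for $\lambda>0$ is Theorem \ref{main}(2). Suppose $\lambda<0$. By \eqref{graph}, for a small fixed $\delta>0$ the graphs of $\pm\delta e^{\lambda(t-t_0)/2}\phi$ are upper and lower barriers for $t\ge t_0$. An ancient flow that converges backward to $\Sigma$ in Hausdorff distance lies between them for every sufficiently negative $t_0$. Letting $t_0\to-\infty$ shows that it is contained in $\Sigma$. Being embedded, it has multiplicity one.
\end{proof}

\end{document}
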